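\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{center}{\Large\bf Reflection positive measures for Wightman fields}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\begin{center}{\bf Abstract}\end{center}
\noindent
We ask when a Hermitian scalar Wightman field in dimension $d\ge2$ comes from a Euclidean probability measure. Its Schwinger functions must be real. We prove that this is sufficient for every field with a strong cluster property, which allows power singularities of any order at short distances. We construct a Euclidean invariant, mixing, reflection positive probability measure on $\mathcal S'(\R^d)$ whose moments at non-coinciding points are the Schwinger functions. Its Osterwalder--Schrader Hilbert space and Hamiltonian are exactly those of the field. If the cluster estimate holds without a short distance weight, the measure has exponential moments. No sharp-time fields are needed, and the only positivity assumed is that of the Wightman axioms. The result applies, for example, to the field ${:}\bar\psi\psi{:}$ of a massive Dirac particle in four dimensions.}

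\section{Introduction}

In Euclidean quantum field theory, a relativistic field is obtained from a probability measure $\mu$ on a space of distributions over $\R^d$. If $\mu$ is Euclidean invariant and reflection positive, it determines a Hilbert space and a positive Hamiltonian. Under regularity assumptions, the moments of $\mu$ can be continued analytically to Wightman functions. This passage from measures to fields was worked out in \cite{Nelson,OS1,OS2,Hegerfeldt,Frohlich}, see also \cite{GJ}.

The opposite passage is much less understood. Every Wightman field has Schwinger functions $S_n$, which are Euclidean invariant and reflection positive \cite{OS1}. However, they are defined only at non-coinciding points, and the axioms do not supply the positivity which moments must have (Nelson--Symanzik positivity). The problem is to find a Euclidean invariant, reflection positive probability measure $\mu$ such that
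\begin{equation}\label{moments}
\int\la\omega,f_1\ra\dotsm\la\omega,f_n\ra\,d\mu(\omega)=\int S_n(x_1,\dots,x_n)\prod_{j=1}^nf_j(x_j)\,dx_j
\end{equation}
for all test functions $f_1,\dots,f_n$ with mutually disjoint supports. One also wants the Hilbert space determined by $\mu$ to be that of the field, with no additional states.

Borchers and Yngvason \cite{BY1} characterized the sequences of distributions that are moments of a positive measure, by positivity on all positive polynomials. In \cite{BY2}, they determined when Schwinger functions at non-coinciding points can be represented by a complex measure. Euclidean invariance of such representations was studied by Yngvason \cite{Yngvason}. Simon \cite{Simon} and Klein \cite{Klein} obtained positive Euclidean measures from relativistic theories, assuming that sharp-time fields exist and that the semigroup $e^{-tH}$ has a positivity property relative to them.

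A second difficulty arises when the functions $S_n$ are not locally integrable, as for the bilinears in a free Fermi field. Abdesselam's construction of composite fields as random distributions \cite{Abdesselam} stops at this threshold. Garban and Kupiainen \cite[Question~2]{GK} ask which correlation functions are the moments of a random distribution. They give evidence against the existence of a critical Ising energy field which is a function of the Ising configuration and has exponential moments.

In this paper, we solve the problem for all Hermitian scalar fields with the strong cluster property of Definition~\ref{defSC}. For such a field, a measure with all the above properties exists if and only if the functions $S_n$ are real (Theorem~\ref{main}). The class includes the Wick polynomials in massive free Bose and Fermi fields, among them the energy field of the massive, though not of the critical, Ising theory.

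The construction uses the freedom left at coinciding points. Adding to a Euclidean field a centered noise with independent values at every point changes neither \eqref{moments} nor the Hilbert space. We look for a noise which makes the sum a positive measure. We first show that the partition function of the field is positive for all small real sources. We next construct a Gaussian--Poisson noise whose law changes by a \emph{bounded} density under a shift by a Dirac mass. These two facts suffice in the integrable case. For singular fields, we insert a short distance cutoff which depends nonlinearly on the test function and is switched off next to any gap in its support. Reflection positivity does not see such a cutoff. Finally, we identify the Hilbert space.

We do not claim that $\mu$ is a Markov field, or that it satisfies the analyticity and regularity axioms of \cite{GJ}. In the singular case, $\mu$ has infinite variance, although all the integrals \eqref{moments} converge absolutely.

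\section{Schwinger functions}

\subsection{The Wightman field}

Let $\varphi$ be a Hermitian scalar Wightman field in dimension $d\ge2$, with Hilbert space $\mathcal H$, cyclic vacuum $\Omega$ and Hamiltonian $H$. We write $x=(x^0,\dots,x^{d-1})$ and $\R^d_+:=\{x^0>0\}$. Let $\theta$ be the reflection of $x^0$, and let $e_0$ be the unit vector in this direction. By $\D$ we denote the space of real smooth functions on $\R^d$ with compact support, and $\theta f:=f\circ\theta$. The letter $C$ stands for constants which may change from line to line.

Let $\Gamma_0$ be the space of finite subsets of $\R^d$, with the Lebesgue--Poisson measure
$$\int F(\xi)\,d\xi:=F(\varnothing)+\sum_{n\ge1}\frac1{n!}\int F(\{x_1,\dots,x_n\})\,dx_1\dotsm dx_n.$$
We use the following facts from \cite{OS1}. At non-coinciding points, the Schwinger functions are continuous, symmetric, and invariant under translations and rotations. So they form a function $S$ on $\Gamma_0$, with $S(\varnothing)=1$. There are vectors $\Phi(\xi)$, $\xi\subset\R^d_+$, which are total in $\mathcal H$ and satisfy $\Phi(\varnothing)=\Omega$ and
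\begin{equation}\label{OS}
(\Phi(\xi),\Phi(\xi'))_{\mathcal H}=S(\theta\xi\cup\xi'),\qquad e^{-tH}\Phi(\xi)=\Phi(\xi+te_0),\quad t\ge0.
\end{equation}
Space translations and rotations act on $\Phi(\xi)$ by moving $\xi$. (In \cite{OS1}, the vectors are smeared and time ordered. The pointwise form follows from the continuity and symmetry of $S$.) The scalar product is antilinear in the first argument.

By \eqref{OS}, $S(\theta\xi)=\overline{S(\xi)}$. Hence $S$ is real if and only if it is invariant under all Euclidean motions, including reflections. Reality is clearly necessary for \eqref{moments}, and we assume it from now on.

\subsection{The strong cluster property}

The truncated function $T$ is defined by $S(\xi)=\sum T(\xi_1)\dotsm T(\xi_k)$, the sum being over all partitions of $\xi$ into nonempty sets. Thus, given absolute convergence,
\begin{equation}\label{blocks}
\int g(\xi)S(\xi)\,d\xi=\sum_{k\ge0}\frac1{k!}\int_{\xi_1,\dots,\xi_k\ne\varnothing}g(\xi_1\cup\dots\cup\xi_k)\prod_{i=1}^kT(\xi_i)\,d\xi_i.
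\end{equation}
For $\kappa\ge0$ and $x\in\xi$, we set
$$\rho(x,\xi):=\min\{1,\dist(x,\xi\setminus\{x\})\},\qquad W(\xi):=\prod_{x\in\xi}\rho(x,\xi)^\kappa.$$
Note that $W(\xi\cup\xi')\le W(\xi)W(\xi')$ for disjoint $\xi,\xi'$. Note also that the open balls with centers $x\in\xi$ and radii $\rho(x,\xi)/2$ are disjoint.

\begin{definition}\label{defSC}
The field has the \emph{strong cluster property with exponent $\kappa\ge0$} if there is a constant $C$ such that, for all $n\ge1$,
\begin{equation}\label{SC}
\int (W|T|)(\{0,x_2,\dots,x_n\})\,dx_2\dotsm dx_n\le C^nn!\,.
\end{equation}
\end{definition}

\begin{remark}
For $\kappa=0$, this says that the susceptibilities of all orders converge absolutely and grow like the derivatives of an analytic function. It is an integrated form of the decay estimates studied in \cite{DIS,EMS}. The weight $W$ allows for singularities as in the nearest neighbor bounds of \cite{Abdesselam}. There are $n^{n-2}$ trees on $n$ vertices, so \eqref{SC} holds if, for some $M>0$,
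\begin{equation}\label{tree}
W(\xi)|T(\xi)|\le C^{|\xi|}\sum_{\text{trees on }\xi}\ \prod_{\text{edges }xy}e^{-M|x-y|}.
\end{equation}
\end{remark}

\begin{example}\label{Wick}
Let $\varphi$ be a Hermitian scalar Wick polynomial of degree $k$ in finitely many massive free Bose or Fermi fields and their derivatives, acting in its cyclic subspace. The propagators are bounded by $C|x|^{-2a}e^{-M|x|}$ for some $a,M>0$. Furthermore, $T(\xi)$ is a sum over connected loopless multigraphs on $\xi$ with degrees at most $k$. Take $\kappa=k(a+d)$. Since $|x-y|^2\ge\rho(x,\xi)\rho(y,\xi)$,
$$W(\xi)|T(\xi)|\le C^{|\xi|}\sum_{\text{multigraphs}}\ \prod_{\text{edges }xy}\rho(x,\xi)^d\rho(y,\xi)^de^{-M|x-y|}.$$
By the disjointness of the balls, $\sum_{y\in\xi}\rho(y,\xi)^de^{-M|x-y|}\le C$. Hence, once a spanning tree is chosen, the sum over the other edges is at most $C^{|\xi|}$. This gives \eqref{tree}.

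For ${:}\bar\psi\psi{:}$ in even dimension, $T$ is a real linear combination of traces of products of Euclidean gamma matrices, so it is real. The same holds for the Majorana bilinear in $d=2$, which is the energy field of the massive Ising theory. In these examples, $S_2$ is not locally integrable.
\end{example}

Below, we assume \eqref{SC}. For small $\varepsilon>0$ and a bounded Borel set $\Lambda$ of volume $|\Lambda|$, it gives
\begin{equation}\label{tau}
\int_{\xi\cap\Lambda\ne\varnothing}\varepsilon^{|\xi|}W|T|\,d\xi\le|\Lambda|\tau(\varepsilon),\qquad
\int_{\xi\subset\Lambda}\varepsilon^{|\xi|}W|S|\,d\xi\le e^{|\Lambda|\tau(\varepsilon)}.
\end{equation}
Here $\tau(\varepsilon):=\sum_{n\ge1}n(C\varepsilon)^n$ tends to zero with $\varepsilon$.

\subsection{Positivity of partition functions}

The proof of the next theorem is Dobrushin's induction \cite{Dobrushin}, under a condition of Koteck\'y--Preiss type \cite{KP}. Positivity of partition functions with small activities of either sign was used to construct point processes in \cite{AS,KLS}.

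\begin{theorem}\label{positivity}
There exists $\varepsilon_0>0$, with $\tau(\varepsilon_0)<\infty$, such that the following holds. Let $g:\Gamma_0\to\R$ be measurable, with $g(\varnothing)=1$, $|g(\xi)|\le\varepsilon_0^{|\xi|}W(\xi)$, and
\begin{equation}\label{range}
g(\xi\cup\xi')=g(\xi)g(\xi')\quad\text{if }\dist(\xi,\xi')>\sqrt d.
\end{equation}
Then $\int_{\xi\subset\Lambda}gS\,d\xi>0$ for each bounded Borel set $\Lambda$.
\end{theorem}

\begin{proof}
We may assume that $g(\xi)=0$ unless $\xi\subset\Lambda$. Let $\xi^*$ be the set of $z\in\Z^d$ with $\dist(z,\xi)\le2\sqrt d$. Then $|\xi^*|\le C|\xi|$, and \eqref{range} applies whenever $\xi^*$ and $\xi'^*$ are disjoint. For a nonempty finite $A\subset\Z^d$, put
$$u(A):=\exp\bigg[\int_{\xi^*=A}\varepsilon_0^{|\xi|}W|T|\,d\xi\bigg]-1.$$
By \eqref{tau}, we can choose $\varepsilon_0$ so that $\sum_{A\ni z}4^{|A|}u(A)\le\log2$ for all $z$.

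We call a collection of sets connected if its intersection graph is connected. Let $U\subset\Z^d$ be finite and $z\in U$. We claim that
\begin{equation}\label{animals}
1+\sum_{\mathcal A}\prod_{A\in\mathcal A}2^{|A|}u(A)\le2,
\end{equation}
where $\mathcal A$ runs over the connected collections of subsets of $U$ which cover $z$. Indeed, remove from $\mathcal A$ the sets containing $z$. The rest splits into connected collections in $U\setminus\{z\}$ with disjoint unions, and each of them covers a point of a removed set. By induction on $|U|$, the left hand side of \eqref{animals} is at most $\prod_{A\ni z}(1+4^{|A|}u(A))\le2$.

Let $Z_U:=\int_{\xi^*\subset U}gS\,d\xi$, so that $Z_\varnothing=1$. In \eqref{blocks}, we separate the connected component of $\xi_1^*,\dots,\xi_k^*$ which covers $z$, if there is one. By \eqref{range},
$$Z_U=Z_{U\setminus\{z\}}+\sum_{Y:\,z\in Y\subset U}c(Y)Z_{U\setminus Y},$$
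where $c(Y)$ is the contribution to \eqref{blocks} of the connected families with union $Y$. We have $|c(Y)|\le\sum_{\mathcal A}\prod_{A\in\mathcal A}u(A)$, the sum being over the connected collections with union $Y$. So $\sum_Y2^{|Y|}|c(Y)|\le1$ by \eqref{animals}.

We now get $Z_U\ge\frac12Z_{U\setminus\{z\}}>0$ by induction on $|U|$, because the induction hypothesis gives $0<Z_{U\setminus Y}\le2^{|Y|-1}Z_{U\setminus\{z\}}$. It remains to take $U$ large.
\end{proof}

\section{The noise}

All measures in this section are finite Borel measures on $\D'$. We denote their convolution by $*$ and the unit mass at $h\in\D'$ by $\delta_h$. By a Poisson sum with a given finite intensity we mean the sum of the points of the corresponding Poisson process in $\D'$.

\subsection{Two comparison lemmas}

Let $\Delta:=[-2,3)^d$. We fix an integer $s\ge0$ and put $m:=s+2d+3$. By $\|h\|$ we denote the norm of a distribution $h$ as a functional on $C^s(\overline\Delta)$. Let $\gamma$ be the centered Gaussian measure with covariance
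$$\|f\|_\Delta^2:=\sum_{k\le m}\int_\Delta|\nabla^kf|^2\,dx.$$
Its Cameron--Martin space $\mathfrak h$ consists of the distributions which are bounded with respect to $\|\cdot\|_\Delta$, with the dual norm $|\cdot|_{\mathfrak h}$.

\begin{lemma}\label{Jensen}
Let $\zeta$ be a bounded random element of $\mathfrak h$ with law $\alpha$ and mean $h$. Then
$$\gamma*\delta_h\le\exp\big(\tfrac12\E|\zeta-h|_{\mathfrak h}^2\big)\,\gamma*\alpha.$$
\end{lemma}

\begin{proof}
By the Cameron--Martin formula, $\gamma*\delta_h$ has density $\exp(I(h)-\frac12|h|_{\mathfrak h}^2)$ with respect to $\gamma$, where $I:\mathfrak h\to L^2(\gamma)$ is a linear isometry. By Jensen's inequality, the density of $\gamma*\alpha$ is at least $\exp(I(h)-\frac12\E|\zeta|_{\mathfrak h}^2)$.
\end{proof}

\begin{lemma}\label{carry}
Let $\pi$ be a probability measure, let $\mathcal L_l$, $l\ge l_0$, be families of probability measures, and let $K>0$ and $\lambda_l>0$, with $\lambda_l\to0$. Assume that, for each $\eta\in\mathcal L_l$:
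\begin{itemize}
\item[\rm(a)] the law of the Poisson sum with intensity $\lambda_l\eta$ is a convolution factor of $\pi$;
\item[\rm(b)] $\pi*\eta*\eta\le K\pi*\eta'$, where $\eta'$ is a convex combination of elements of $\mathcal L_{l+1}$.
\end{itemize}
Then, for each $\eta\in\mathcal L_l$,
\begin{equation}\label{series}
\pi*\eta\le\bigg(\sum_{n\ge0}K^n\,\frac{\lambda_l\dotsm\lambda_{l+n-1}}{\lambda_{l+n}}\bigg)\pi.
\end{equation}
\end{lemma}

\begin{proof}
Write $\pi=\pi'*\sum_kp_k\eta^{*k}$, where $p_k$ are the Poisson probabilities with parameter $\lambda_l$. Since $p_0=p_1/\lambda_l$ and $p_k\le\lambda_lp_{k-1}$ for $k\ge1$,
$$\pi*\eta\le\lambda_l^{-1}\pi+\lambda_l\,\pi*\eta*\eta\le\lambda_l^{-1}\pi+K\lambda_l\,\pi*\eta'.$$
We iterate this inequality. After $n$ steps, the remainder has total mass $K^n\lambda_l\dotsm\lambda_{l+n-1}$, which tends to zero.
\end{proof}

\subsection{Quasi-invariance with bounded densities}

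Let $V:=\bigoplus_{k\le s+d+1}(\R^d)^{\otimes k}$ and $Jf(x):=(\nabla^kf(x))_{k\le s+d+1}\in V$. By the Sobolev inequalities,
\begin{equation}\label{Sobolev}
\|f\|_{C^s(\overline\Delta)}\le C\int_\Delta|Jf|\,dx,\qquad\|Jf\|_{C^1(\overline\Delta)}\le C\|f\|_\Delta.
\end{equation}
We identify $(x,q)\in\Delta\times V$ with the multipole $f\mapsto\la q,Jf(x)\ra$. Fix $\beta\in(0,1]$. Let $\pi^0$ be the convolution of $\gamma$ with the law of the Poisson sum of multipoles with intensity $e^{-|q|^\beta}dx\,dq$. Noises built in this way from the derivatives of the test function go back to \cite[Chap.~III, \S4]{GV}.

\begin{theorem}\label{shift}
Let $\beta_0:=(d+\beta)/(d+1)$. For each $h$ with $\|h\|<\infty$,
$$\pi^0*\delta_h\le\exp\big[C(1+\|h\|)^{\beta_0}\big]\,\pi^0.$$
\end{theorem}

\begin{proof}
Let $\mathcal L_l$, $l\ge0$, consist of the uniform distributions on the sets $Q\times Q'$. Here $Q\subset\Delta$ is a dyadic cube of side $2^{-l}$, and $Q'$ is an axis-parallel unit cube contained in $[-2^{l+1},2^{l+1}]^{\dim V}$. Condition (a) of Lemma~\ref{carry} holds for $\pi^0$ with $\lambda_l=2^{-ld}\exp(-c2^{\beta l})$, for a suitable $c>0$.

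By \eqref{Sobolev}, the diameter of $Q\times Q'$ in $\mathfrak h$ is bounded, uniformly in $l$. For multipoles $e,e'\in Q\times Q'$, Lemma~\ref{Jensen} therefore gives
$$\gamma*\delta_{e+e'}\le K\gamma*\tfrac12(\delta_{2e}+\delta_{2e'}).$$
The uniform distribution on $Q\times2Q'$ is a convex combination of elements of $\mathcal L_{l+1}$. So we get (b) by integrating in $e$ and $e'$.

Since $\beta\le1$, we have $2^{\beta(l+n)}\le2^{\beta l}+\sum_{i=l}^{l+n-1}2^{\beta i}$. Hence the $n$th term in \eqref{series} is at most $K^n2^{d(l+n-n(n-1)/2)}\exp(c2^{\beta l})$, and
\begin{equation}\label{oneatom}
\pi^0*\eta\le\exp(C2^{\beta l})\,\pi^0,\qquad\eta\in\mathcal L_l.
\end{equation}

By \eqref{Sobolev} and the Hahn--Banach theorem, $\la h,f\ra=\int_\Delta\la u,Jf\ra\,dx$ with $|u|\le C\|h\|$. Let $l\ge0$ be the least integer with $\sup|u|\le M:=2^{l(d+1)}$. Write each coordinate of $u$ as $u_i=u_i^+-u_i^-$, where $u_i^\pm:=M\pm u_i/2\in[M/2,3M/2]$.

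For each dyadic cube $Q\subset\Delta$ of side $2^{-l}$, each $i$ and each sign, we choose a multipole $(x,q)$ independently, as follows. The point $x\in Q$ has density proportional to $u_i^\pm$. The vector $q$ is independent of $x$ and uniform on the unit cube centered at $\pm\int_Qu_i^\pm\,dx$ times the $i$th basis vector. The law of $(x,q)$ is at most $3\eta$ for some $\eta\in\mathcal L_l$.

There are $C2^{ld}$ such multipoles. Their sum has mean $h$, and its variance in $\mathfrak h$ is at most $C2^{ld}$. By Lemma~\ref{Jensen} and repeated use of \eqref{oneatom}, $\pi^0*\delta_h\le\exp(C2^{l(d+\beta)})\pi^0$. Finally, $2^l\le C(1+\|h\|)^{1/(d+1)}$.
\end{proof}

\begin{remark}
In finite dimensions, the Laplace distribution has bounded densities under shifts, which is the reason for its use in differential privacy \cite{DMNS}. The sampling in the proof is a stratified form of Maurey's empirical method \cite{Pisier}.
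\end{remark}

\subsection{Large multipoles}

We now fix the parameters. If $\kappa=0$, we take $s=0$, $\beta=1$ and $\pi:=\pi^0$. If $\kappa>0$, we put $N:=2\cdot3^d+1$, choose an integer $p\ge N(\kappa+d+1)$, and take
$$p':=p+d+1,\qquad s:=p'+3d+1,\qquad\beta:=\tfrac12,\qquad b\in(\beta_0,1).$$
In this case, the noise needs one more component.

Let $r_l:=R^{-l}$, with $R\ge2$ to be chosen. Let $V_p:=\bigoplus_{k<p}(\R^d)^{\otimes k}$, and define
$$D_{l,x}f:=\big(r_l^{k-p}\nabla^kf(x)\big)_{k<p}\in V_p,\qquad\la E_{l,x}(q),f\ra:=\la q,D_{l,x}f\ra.$$
If $x,y\in\Delta$ and $|x-y|\le2r_l$, Taylor's formula gives
\begin{equation}\label{Taylor}
E_{l,x}(q)=E_{l,y}(Uq)+h,\qquad|Uq|\le C_0|q|,\quad\|h\|\le C_0|q|.
\end{equation}
Here $U$ is a unipotent linear map which depends on $(x-y)/r_l$, and $C_0$ depends only on $d$ and $p$. We choose $R$ so that $(C_0/R)^b\le\frac12$.

Let $w$ be the probability density on $V_p$ proportional to $e^{-|q|^b}$, and let $\nu_{l,x}$ be the image of $w(q)\,dq$ under $E_{l,x}$. We define $\pi$ as the convolution of $\pi^0$ with the law of the Poisson sum with intensity
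$$\sum_{l\ge1}r_l^{p+1}\int_\Delta\nu_{l,x}\,dx.$$
This sum has finite first moments, because $\sum_lr_l^{p+1}r_l^{-p}<\infty$. Theorem~\ref{shift} remains true for $\pi$, since convolution with a positive measure preserves inequalities.

For either choice of $\pi$, the \emph{cost} $[\alpha]$ of a positive measure $\alpha$ is the least $c$ such that $\pi*\alpha\le c\pi$. The cost is at least the total mass, and
$$[\alpha+\alpha']\le[\alpha]+[\alpha'],\qquad[\alpha*\alpha']\le[\alpha][\alpha'].$$
The next lemma says that two neighboring large multipoles obey the same bound as one.

\begin{lemma}\label{large}
Let $y\in[0,1)^d$, $1\le l\le k$, and $|x-y|\le r_l$. Then
$$[\nu_{k,y}]\le Cr_k^{-p'},\qquad[\nu_{l,x}*\nu_{k,y}]\le Cr_k^{-p'}.$$
\end{lemma}

\begin{proof}
Let $\eta_k$ be the average of $\nu_{k,y'}$ over the ball $|y'-y|\le r_k$. Take $y'$ in this ball, and $y''$ with $|y''-y|\le r_{k+1}$. We move both multipoles to $y''$ by \eqref{Taylor} and rescale them:
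$$E_{l,x}(q)+E_{k,y'}(q')=E_{k+1,y''}(Mq+M'q')+h,\qquad\|h\|\le C_0(|q|+|q'|).$$
The linear maps $M,M'$ have norms at most $C_0/R$, and $\det M'$ is a positive number which depends only on $d,p,R$. In particular, $|Mq+M'q'|^b\le\frac12(|q|^b+|q'|^b)$. Since $b>\beta_0$, Theorem~\ref{shift} yields
$$[\delta_h]\,w(q)w(q')\le Cw(Mq+M'q')\,e^{-|q|^b/4}.$$
Integrating in $q'$, then in $q$, and averaging in $y''$, we get
\begin{equation}\label{merge}
\pi*\nu_{l,x}*\nu_{k,y'}\le K\pi*\eta_{k+1},
\end{equation}
with $K$ independent of the levels and of the points. The same argument with $q=0$ gives $\pi*\nu_{k,y}\le K\pi*\eta_{k+1}$.

Averaging \eqref{merge} with $l=k$, we see that Lemma~\ref{carry} applies to $\mathcal L_k=\{\eta_k\}$ and $\lambda_k=cr_k^{p'}$, where $c$ is the volume of the unit ball. The $n$th term in \eqref{series} is at most $\lambda_k^{-1}(Kc)^nR^{p'(n-n(n-1)/2)}$. Hence $[\eta_k]\le Cr_k^{-p'}$ for all $k$, and both estimates follow.
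\end{proof}

\section{Sources and their densities}

\subsection{A short distance cutoff}

In this subsection, $\kappa>0$. Fix $b'\in(b,1)$. Fix also an even function $\chi:\R\to[0,1]$ which equals $1$ on $[-1,1]$, vanishes outside $[-2,2]$, and satisfies $|\chi^{(k)}|\le C^{k+1}(k!)^{1/b'}$, see \cite[Sec.~1.3]{Hormander}. We will use the following standard fact, obtained by integrating by parts $k$ times and optimizing in $k$:
\begin{equation}\label{Gevrey}
\|F^{(k)}\|_{L^1(\R)}\le C^{k+1}(k!)^{1/b'}\ \text{for all }k\quad\Longrightarrow\quad|\check F(t)|\le C'e^{-|t|^b}.
\end{equation}
Here $F(u)=\int e^{itu}\check F(t)\,dt$, and $C'$ depends only on $C,b,b'$. For $v\in V_p$, let $\chi_p(v):=\prod_i\chi(v_i)$, the product being over the coordinates.

Let $P$ be a smooth map of the $d$-dimensional torus onto the closed unit ball, for instance $P(t)=(\cos t_1,\ \sin t_1\cos t_2,\ \dots,\ \sin t_1\dotsm\sin t_{d-1}\cos t_d)$. Let $l\ge1$ and $r=r_l$. For each partial derivative $\partial^af$ of order $p'$ and each $n\in\Z^d$, consider the real and imaginary parts of the $n$th Fourier coefficient of
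$$C_1r^{d+1}(1+|n|)^{d+1}\,(\partial^af)\circ(rP),$$
where $C_1$ is a large constant. We list these linear functionals as $\ell_1,\ell_2,\dots$ in the order of increasing $|n|$. Integrating by parts $3d+1$ times, we get
\begin{equation}\label{ell}
|\ell_j(f)|\le Cr^{d+1}j^{-2}\|f\|_{C^s(\{|x|\le r\})}.
\end{equation}
Define
$$\Psi(f):=\prod_j\chi(\ell_j(f)),\qquad K_l(f):=1-\big(1-\chi_p(D_{l,0}f)\big)\Psi(f).$$
For each $f$, only finitely many factors differ from $1$. For $x\in\R^d$ and $O\in O(d)$, we write $f_{x,O}(y):=f(x+Oy)$.

\begin{lemma}\label{cutoff}
If $C_1$ is large enough, the following statements hold for all $l\ge1$, with $r=r_l$.

{\rm(i)} The functional $K_l$ is even and depends only on the restriction of $f$ to the ball $B=\{|x|\le r\}$. It equals $1$ if $|D_{l,0}f|\le1$. It also equals $1$ if $f$ vanishes in a neighborhood of some point of $B$.

{\rm(ii)} Let $x\in[0,1)^d$ and $O\in O(d)$. There is a quadratic form $Q$, $0\le Q(f)\le Cr^d\|f\|_\Delta^2$, such that $i\sin f(x)\,K_l(f_{x,O})\,e^{-Q(f)/2}$ is the Fourier transform of a real signed measure $\sigma$ on $\D'$ with
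$$|\sigma|\le\gamma_Q*(Cr^p\nu_{l,x}+\alpha),\qquad[\alpha]\le Cr^p.$$
Here $\gamma_Q$ is the centered Gaussian measure with covariance $Q$, and $C$ does not depend on $l,x,O$.
\end{lemma}

\begin{proof}
(i) Only the last assertion needs proof. It is clear if $\Psi(f)=0$. Otherwise, $|\ell_j(f)|\le2$ for all $j$. Summing the Fourier series, we get $\sup_B|\nabla^{p'}f|\le CC_1^{-1}r^{-d-1}$, where $C$ depends only on $d$ and $p$. Taylor's formula at the point near which $f$ vanishes now gives $|D_{l,0}f|\le CC_1^{-1}\le1$.

(ii) We regard $\ell_j$, $\Psi$ and $\chi_p$ as functionals of $f$, by evaluating them at $f_{x,O}$. Then
\begin{equation}\label{split}
K_l=\chi_p+(1-\chi_p)(1-\Psi).
\end{equation}
By \eqref{Gevrey}, applied to $\chi(u)$ and $u\chi(u)$, we have $|\check\chi_p|+|\nabla\check\chi_p|\le Cw$. The vectors $D_{l,0}f_{x,O}$ and $D_{l,x}f$ differ by an orthogonal map, and $w$ is radial. So $\chi_p$ is the Fourier transform of a real measure whose variation is at most $C\nu_{l,x}$.

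The scalar component of $D_{l,x}f$ is $r^{-p}f(x)$. Hence multiplication by $i\sin f(x)$ replaces $\check\chi_p$ with half the difference of two of its translates, by $\pm r^p$ in this coordinate. Thus $i\sin f(x)\,\chi_p$ is the Fourier transform of a real measure whose variation is at most $Cr^p\nu_{l,x}$.

We turn to the second term in \eqref{split}. For $v\ge1$, let $F_v(u):=(\chi(u)-1)e^{-v^2u^2/2}$. For $|u|\ge1$, Cauchy's estimate on a disc of radius $\frac14$ bounds the $k$th derivative of $e^{-v^2u^2/2}$ by $4^kk!\,e^{-v^2u^2/4}$. Hence \eqref{Gevrey} applies to $e^{v^2/8}F_v$, uniformly in $v$. The centered normal density $n_v$ of variance $v^2$ is at least $1/(Cv)$ on $[-1,1]$. Therefore,
\begin{equation}\label{Fv}
|\check F_v|\le Cve^{-v^2/8}\;n_v*e^{-|\cdot|^b}.
\end{equation}

Put $v_j:=j/r$ and $Q:=\sum_jv_j^2\ell_j^2$. The bound on $Q$ follows from \eqref{ell} and \eqref{Sobolev}. Let $\alpha_j$ be the image of $Cv_je^{-v_j^2/8}e^{-|t|^b}dt$ under $t\mapsto t\ell_j$. Since $\|\ell_j\|\le C$ and $b>\beta_0$, Theorem~\ref{shift} gives $[\alpha_j]\le Cv_je^{-v_j^2/8}$. Now
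$$(\Psi-1)e^{-Q/2}=\sum_I\ \prod_{j\in I}F_{v_j}(\ell_j)\prod_{j\notin I}e^{-v_j^2\ell_j^2/2},$$
where $I$ runs over the nonempty finite sets of indices. By \eqref{Fv}, this is the Fourier transform of a real measure whose variation is at most $\gamma_Q*\alpha'$. Here $\alpha'$ is the sum over $I$ of the convolutions of the $\alpha_j$, $j\in I$, and
$$[\alpha']\le\prod_j(1+[\alpha_j])-1\le Cr^{p+p'}.$$
Finally, $i\sin f(x)\,(1-\chi_p)$ is the Fourier transform of a real measure whose variation has cost at most $Cr^{-p'}$, by Theorem~\ref{shift} and Lemma~\ref{large}. We take for $\alpha$ the convolution of this variation with $\alpha'$.
\end{proof}

\subsection{The densities}

Let $K_0:=1$. If $\kappa>0$, the \emph{level} $l(x,\xi)$ of $x\in\xi$ is the largest $l\ge0$ with $\rho(x,\xi)\le r_l$. If $\kappa=0$, all points have level $0$. For $f\in\D$, we define the source
\begin{equation}\label{source}
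A_f(\xi):=\prod_{x\in\xi}\bigg(\sin f(x)\int_{O(d)}K_{l(x,\xi)}(f_{x,O})\,dO\bigg),
\end{equation}
where $dO$ is the normalized Haar measure. The source vanishes unless $\xi\subset\supp f$. It is unchanged when $f$ and $\xi$ are moved by the same Euclidean motion, and $A_{-f}(\xi)=(-1)^{|\xi|}A_f(\xi)$. For fixed $f$ and $\xi$, Lemma~\ref{cutoff}\,(i) gives
\begin{equation}\label{small}
A_{tf}(\xi)=\prod_{x\in\xi}\sin tf(x)\quad\text{for small }|t|.
\end{equation}

\begin{lemma}\label{mult}
Let $f,f'\in\D$ have disjoint supports, and let $\xi\subset\supp f$ and $\xi'\subset\supp f'$. Then $A_{f+f'}(\xi\cup\xi')=A_f(\xi)A_{f'}(\xi')$.
\end{lemma}

\begin{proof}
By symmetry, it suffices to compare the factors which belong to a point $x\in\xi$. We have $k:=l(x,\xi\cup\xi')\ge l:=l(x,\xi)$, and we may assume that $k\ge1$. Let $B$ be the closed ball with center $x$ and radius $r_k$. It contains a nearest neighbor of $x$ in $\xi\cup\xi'$.

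If $B$ does not meet $\supp f'$, then $k=l$ and $f+f'=f$ on $B$, so the factors agree. Otherwise, the connected set $B$ meets both supports, and hence contains a point outside both. By Lemma~\ref{cutoff}\,(i), both factors are then equal to $\sin f(x)$.
\end{proof}

Let $c_0$ be a large constant, and let $\gamma'$ be the centered Gaussian measure with covariance $c_0\|f\|_\Delta^2$. For $z\in\Z^d$, let $\pi_z$ and $\gamma'_z$ be the translates of $\pi$ and $\gamma'$ to the cube $z+\Delta$. Take independent random distributions $X_z$ with laws $\gamma'_z*\pi_z$, and set
$$X:=\sum_zX_z,\qquad L_0(f):=\E e^{i\la X,f\ra}.$$
Each point of $\R^d$ lies in exactly $5^d$ of the cubes. So $L_0(f)=\exp\int_{\R^d}F\big((\nabla^kf(x))_{k\le m}\big)\,dx$, where $F$ is real, even and $O(d)$-invariant, and $F(0)=0$. Hence $L_0$ is positive, even and Euclidean invariant, and the values of $X$ at functions with disjoint supports are independent. For $f$ supported in a fixed ball, $\E|\la X,f\ra|\le C\|f\|_{C^m}$. If $\kappa=0$, then $\E e^{c|\la X,f\ra|}<\infty$ for some $c=c(f)>0$.

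\begin{theorem}\label{density}
If $c_0$ is large enough, there are real random variables $g(\xi)$, jointly measurable in $\xi\in\Gamma_0$ and the sample point, which satisfy $g(\varnothing)=1$, \eqref{range}, and
\begin{equation}\label{g}
|g(\xi)|\le C_2^{|\xi|}W(\xi),\qquad\E\big[g(\xi)e^{i\la X,f\ra}\big]=i^{|\xi|}A_f(\xi)L_0(f),\quad f\in\D.
\end{equation}
\end{theorem}

\begin{proof}
Fix $\xi\ne\varnothing$. Let $Z$ be the set of $z\in\Z^d$ for which $z+[0,1)^d$ meets $\xi$. Let $\pi_Z$ and $\gamma'_Z$ be the convolutions of the $\pi_z$ and of the $\gamma'_z$ over $z\in Z$. A bound on the cost with respect to one of these $\pi_z$ implies the same bound with respect to $\pi_Z$. In this proof, costs refer to $\pi_Z$.

Step 1. Let $\xi_+$ be the set of points of level at least $1$, and write $r_x:=r_{l(x,\xi)}$ for $x\in\xi_+$. Join each $x\in\xi_+$ by an edge to one of its nearest neighbors $n(x)$. Then $|x-n(x)|\le r_x$, $n(x)\in\xi_+$, and $r_{n(x)}\le r_x$.

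Two points with the same nearest neighbor are seen from it at an angle of at least $60$ degrees. So there are at most $3^d$ such points, and each edge meets at most $2\cdot3^d$ others. We can therefore color the edges with $N$ colors so that edges of the same color are disjoint. Choosing the best color, we get a set $\xi_1\subset\xi_+$ such that the pairs $\{x,n(x)\}$, $x\in\xi_1$, are disjoint and
\begin{equation}\label{matching}
\prod_{x\in\xi_1}r_x\le\prod_{x\in\xi_+}r_x^{1/N}.
\end{equation}

Step 2. Fix $O_x\in O(d)$ for each $x\in\xi$. For $x\in\xi_+$, Lemma~\ref{cutoff}\,(ii), translated to the unit cube containing $x$, gives a form $Q_x$ and a signed measure $\sigma_x$. We have $|\sigma_x|\le\gamma_{Q_x}*\varkappa_x$, where $\varkappa_x=Cr_x^p\nu_{l(x,\xi),x}+\alpha_x$ and $[\alpha_x]\le Cr_x^p$. We expand $\varkappa_x*\varkappa_{n(x)}$ into four terms and use Lemma~\ref{large} together with $r_{n(x)}\le r_x$. This gives
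$$[\varkappa_x]\le Cr_x^{p-p'},\qquad[\varkappa_x*\varkappa_{n(x)}]\le Cr_x^p\,r_{n(x)}^{p-p'}.$$

For a point $x$ of level $0$, let $Q_x:=0$, let $\sigma_x$ be the two-point signed measure with Fourier transform $i\sin f(x)$, and let $\varkappa_x:=|\sigma_x|$. Then $[\varkappa_x]\le C$ by Theorem~\ref{shift}.

Let $\varkappa$ be the convolution of all the $\varkappa_x$. We group its factors into the pairs of Step~1 and single points. By \eqref{matching},
\begin{equation}\label{total}
[\varkappa]\le C^{|\xi|}\prod_{x\in\xi_+}r_x^{p-p'}\prod_{x\in\xi_1}r_x^{p'}\le C^{|\xi|}\prod_{x\in\xi_+}r_x^{p'/N-d-1}\le C_2^{|\xi|}W(\xi).
\end{equation}
For $\kappa>0$, the last inequality follows from $p'/N-d-1\ge\kappa$ and $r_{l(x,\xi)}<R\rho(x,\xi)$ for all $x\in\xi$. For $\kappa=0$, the set $\xi_+$ is empty.

Step 3. The sum of $r_x^d$ over the points of $\xi_+$ in a unit cube is bounded, because the balls of radii $\rho(x,\xi)/2$ are disjoint. So we can choose $c_0$, independently of $\xi$, such that the form
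$$Q'(f):=c_0\sum_{z\in Z}\|f\|_{z+\Delta}^2-\sum_{x\in\xi}Q_x(f)$$
is nonnegative. Let $\sigma$ be the convolution of $\gamma_{Q'}$, $\pi_Z$ and all the $\sigma_x$. By \eqref{total},
$$|\sigma|\le\gamma'_Z*\pi_Z*\varkappa\le C_2^{|\xi|}W(\xi)\,\gamma'_Z*\pi_Z.$$
Thus $\sigma$ has a real density bounded by $C_2^{|\xi|}W(\xi)$. The Fourier transform of $\sigma$ is that of $\gamma'_Z*\pi_Z$ multiplied by $\prod_{x\in\xi}i\sin f(x)\,K_{l(x,\xi)}(f_{x,O_x})$.

The exponentials are total in the separable space $L^2(\gamma'_Z*\pi_Z)$. Hence, for each of the countably many $Z$, the density is a measurable $L^2$-valued function of $\xi$ and the $O_x$. We average it over the $O_x$ and choose a jointly measurable version $G_\xi$ with the same bound.

Step 4. Split $\xi$ into clusters by linking points at distance at most $\sqrt d$. If there is one cluster, set $g(\xi):=G_\xi(\sum_{z\in Z}X_z)$. In general, let $g(\xi)$ be the product of these variables over the clusters, so that \eqref{range} holds. Different clusters meet different unit cubes, and so use independent variables $X_z$. Both $W$ and $A_f$ factorize over the clusters. This proves \eqref{g}.
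\end{proof}

\section{The Euclidean measure}

\subsection{Construction of the measure}

For a probability measure $\mu$ on $\mathcal S'(\R^d)$, let $L^2_+(\mu)$ be the closed linear span in $L^2(\mu)$ of the functions $e^{i\la\cdot,f\ra}$ with $f\in\D$, $\supp f\subset\R^d_+$. These are the square integrable functions of the field at positive times.

\begin{theorem}\label{main}
Let $\varphi$ be a Hermitian scalar Wightman field in dimension $d\ge2$. Assume that its Schwinger functions are real and that it has the strong cluster property with exponent $\kappa\ge0$. Then there exists a probability measure $\mu$ on $\mathcal S'(\R^d)$ with the following properties.

{\rm(i)} The measure $\mu$ is invariant under all Euclidean motions and mixing under translations.

{\rm(ii)} For $f_1,\dots,f_n\in\D$ with mutually disjoint supports, the function $\prod_j\la\omega,f_j\ra$ is $\mu$-integrable, and \eqref{moments} holds.

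{\rm(iii)} The measure $\mu$ is reflection positive, and its Osterwalder--Schrader Hilbert space is $\mathcal H$. More precisely, there is a linear contraction $\mathcal V:L^2_+(\mu)\to\mathcal H$ with dense range such that $\mathcal V1=\Omega$ and
\begin{equation}\label{RP}
\int\overline{F(\theta\omega)}\,G(\omega)\,d\mu(\omega)=(\mathcal VF,\mathcal VG)_{\mathcal H},\qquad F,G\in L^2_+(\mu).
\end{equation}
It intertwines the translation by $te_0$, $t\ge0$, with $e^{-tH}$, and the space translations and rotations with their action on $\mathcal H$.

{\rm(iv)} If $\kappa=0$, then for each $f\in\D$ there is $c>0$ with $\int e^{c|\la\omega,f\ra|}\,d\mu(\omega)<\infty$.
\end{theorem}

\begin{proof}
Put $\varepsilon:=\varepsilon_0/C_2$. We construct a measure for which the right hand side of \eqref{moments} is multiplied by $\varepsilon^n$. Its image under $\omega\mapsto\omega/\varepsilon$ is then the required measure.

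Step 1. For $f\in\D$, define
\begin{equation}\label{L}
L(f):=L_0(f)\int(i\varepsilon)^{|\xi|}A_f(\xi)S(\xi)\,d\xi.
\end{equation}
By \eqref{g},
\begin{equation}\label{Abound}
\varepsilon^{|\xi|}|A_f(\xi)|L_0(f)\le\varepsilon_0^{|\xi|}W(\xi),
\end{equation}
so the integral converges absolutely by \eqref{tau}. The functional $L$ is Euclidean invariant, and $L(0)=1$.

For a ball $\Lambda$, let $Y_\Lambda:=\int_{\xi\subset\Lambda}\varepsilon^{|\xi|}g(\xi)S(\xi)\,d\xi$. This random variable is bounded by \eqref{tau}. It is positive by Theorem~\ref{positivity}, applied at each sample point. By \eqref{g} and Fubini's theorem,
\begin{equation}\label{local}
L(f)=\E\big[Y_\Lambda e^{i\la X,f\ra}\big]\quad\text{if }\supp f\subset\Lambda.
\end{equation}
Hence $L$ is positive definite.

The number $\|f\|_*:=\E[Y_\Lambda|\la X,f\ra|]$ is determined by the function $t\mapsto L(tf)$. So it does not depend on $\Lambda\supset\supp f$, and it is a translation invariant seminorm on $\D$. For $f$ supported in a fixed ball, $\|f\|_*\le C\|f\|_{C^m}$. A partition of unity then bounds $\|\cdot\|_*$ by a Schwartz seminorm. Since $|L(f)-L(f')|\le\|f-f'\|_*$, the Minlos theorem gives a Euclidean invariant probability measure $\mu$ on $\mathcal S'(\R^d)$ with Fourier transform $L$.

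By \eqref{local}, the law of $\omega$ in $\Lambda$ has a bounded density with respect to that of $X$. This implies (iv). It also implies the integrability in (ii), because the variables $\la X,f_j\ra$ are independent and integrable.

Step 2. Let $f_1,\dots,f_n,f$ have mutually disjoint supports. We claim that
\begin{multline}\label{mixed}
\int e^{i\la\omega,f\ra}\prod_{j=1}^n\la\omega,f_j\ra\,d\mu(\omega)\\
=\varepsilon^nL_0(f)\iint(i\varepsilon)^{|\xi|}A_f(\xi)\,S(\{x_1,\dots,x_n\}\cup\xi)\,d\xi\prod_{j=1}^nf_j(x_j)\,dx_j,
\end{multline}
the integral being absolutely convergent. For $f=0$, this is (ii).

Let $\Lambda$ contain all the supports. By \eqref{local} and Fubini's theorem, the left hand side equals the absolutely convergent integral
$$\int_{\zeta\subset\Lambda}\varepsilon^{|\zeta|}S(\zeta)\,\E\Big[g(\zeta)e^{i\la X,f\ra}\prod_j\la X,f_j\ra\Big]\,d\zeta.$$
To find the expectation, we write \eqref{g} for $f+\sum_jt_jf_j$ and apply $i^{-n}\partial_{t_1}\dotsm\partial_{t_n}$ at zero. The result vanishes unless $\zeta$ lies in the union of the supports. In that case, by Lemma~\ref{mult} and \eqref{small}, the factor which depends on $t_j$ is, near zero,
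$$L_0(t_jf_j)\prod_{x\in\zeta\cap\supp f_j}i\sin t_jf_j(x).$$
The function $t\mapsto L_0(tf_j)$ is even and continuously differentiable. So the derivative at zero is $if_j(x_j)$ if $\zeta\cap\supp f_j$ is a single point $x_j$, and it is zero otherwise. This proves \eqref{mixed}.

Step 3. Let $f,f'$ be supported in $\R^d_+$. By Lemma~\ref{mult} and the symmetries of $A$,
\begin{equation}\label{gram}
L(f'-\theta f)=L_0(f)L_0(f')\iint\overline{(i\varepsilon)^{|\xi|}A_f(\xi)}\,(i\varepsilon)^{|\xi'|}A_{f'}(\xi')\,S(\theta\xi\cup\xi')\,d\xi\,d\xi',
\end{equation}
with absolute convergence. We set
$$\mathcal Ve^{i\la\cdot,f\ra}:=L_0(f)\lim_{k\to\infty}\int_{\Gamma_k}(i\varepsilon)^{|\xi|}A_f(\xi)\Phi(\xi)\,d\xi.$$
Here $\Gamma_k$, $k\ge1$, consists of the subsets of $\supp f$ with at most $k$ points and mutual distances at least $1/k$. The function $\Phi$ is continuous and bounded on $\Gamma_k$. By \eqref{OS} and the absolute convergence in \eqref{gram}, the integrals form a Cauchy sequence in $\mathcal H$, and \eqref{RP} holds for exponentials.

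The left hand side of \eqref{RP} is bounded by the product of the $L^2(\mu)$ norms of $F$ and $G$. Hence $\mathcal V$ extends to a linear contraction on $L^2_+(\mu)$ which satisfies \eqref{RP}. Clearly $\mathcal V1=\Omega$. The intertwining relations follow from the covariance of $A$ and $\Phi$.

Step 4. Let $f_1,\dots,f_n$ have mutually disjoint supports in $\R^d_+$. Put
$$u:=\varepsilon^n\int\Phi(\{x_1,\dots,x_n\})\prod_jf_j(x_j)\,dx_j,\qquad F_t(\omega):=\prod_j\frac{\sin t\la\omega,f_j\ra}t,$$
and $F_0(\omega):=\prod_j\la\omega,f_j\ra$. For $t\ne0$, $F_t$ is a finite linear combination of exponentials. By \eqref{RP}, and by \eqref{mixed} applied to $\theta f_1,\dots,\theta f_n$,
$$\|\mathcal VF_t-u\|_{\mathcal H}^2=\int(F_t-F_0)(\theta\omega)\,(F_t-F_0)(\omega)\,d\mu(\omega).$$
The integrand is bounded by $4|F_0(\theta\omega)F_0(\omega)|$, which is integrable by (ii). Hence $\mathcal VF_t\to u$ as $t\to0$. By the continuity of $\Phi$, the vectors $u$ together with $\Omega$ are total in $\mathcal H$. So $\mathcal V$ has dense range, and (iii) is proved.

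Step 5. Let $f,f'\in\D$, and let $f'_y$ be the translate of $f'$ by a large vector $y$. We expand $L(f+f'_y)$ by \eqref{blocks}. By Lemma~\ref{mult}, the terms in which no $\xi_i$ meets both supports add up to $L(f)L(f')$. By \eqref{Abound} and \eqref{tau}, the sum of the other terms is bounded by
$$C\int_{\xi\cap\supp f\ne\varnothing,\ \operatorname{diam}\xi\ge|y|-C}\varepsilon_0^{|\xi|}W|T|\,d\xi,$$
with $C$ independent of $y$. This tends to zero as $|y|\to\infty$. Since the exponentials are total in $L^2(\mu)$, the measure is mixing.
\end{proof}

\begin{remark}
By (ii) and analytic continuation, $\mu$ determines the Wightman functions of $\varphi$. If $\kappa=0$, all the moments of $\mu$ exist. They extend the functions $S_n$ to coinciding points, and the extension is at once Euclidean invariant, reflection positive and Nelson--Symanzik positive. It contains contact terms, so it differs from the extension of $S_n$ as a locally integrable function.
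\end{remark}

\subsection{Two open problems}

The uniformity in $n$ in \eqref{SC} is what makes the partition functions in Theorem~\ref{positivity} convergent and positive. We do not know whether Theorem~\ref{main} remains true if this condition is replaced by a mass gap alone.

For $\kappa>0$, the large multipoles make the variance of $\mu$ infinite. A measure with all moments finite would give a reflection positive extension of the Schwinger functions to coinciding points. It would be interesting to know whether, under \eqref{SC}, the existence of such a real, Euclidean invariant extension is also sufficient.

\end{document}
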